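\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\ms}{\mathbf{M}}
\newcommand{\e}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{Supp}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{fact}[lem]{Fact}
\newtheorem{assump}[lem]{Assumption}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{definition}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}

\title[Volume and the smallest minimal subvariety]{On a question of Gromov: volume does not bound the smallest minimal subvariety above the middle dimension}
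\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For all $n\ge 6$ and $n/2<k<n$, we construct closed Riemannian $n$-manifolds of unit volume in which every stationary integral $k$-varifold has arbitrarily large mass. The main case is the critical dimension $n=2k-1$, where an optimal spectral gap is no longer enough. To reach it, we prove a lower bound for minimal subvarieties of every dimension at least two in random abelian covers of hyperbolic manifolds.
\end{abstract}
\maketitle

\section{Introduction}
The min-max theory of Almgren and Pitts \cite{Alm,Pit} provides minimal subvarieties in complete generality:
\begin{quote}
\emph{A closed Riemannian $n$-manifold contains a non-zero stationary integral $k$-varifold for each $1\le k<n$.}
\end{quote}
The theorem does not say how large this varifold is. Gromov asked in \cite{Gro} whether the length of the shortest closed geodesic is at most $C(n)\vol(M)^{1/n}$. Nabutovsky and Rotman \cite{NR1} proved the varifold version of this inequality:
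\begin{quote}
\emph{A closed Riemannian $n$-manifold $M$ contains a non-zero stationary integral $1$-varifold of mass at most $C(n)\vol(M)^{1/n}$.}
\end{quote}
In higher dimensions they obtained bounds that involve the homological filling functions of $M$ in addition to its volume \cite{NR2}. This leaves the higher-dimensional form of Gromov's question.
\begin{ques}\label{q}
Let $2\le k<n$. Does every closed Riemannian $n$-manifold $M$ contain a non-zero stationary integral $k$-varifold of mass at most $C(n)\vol(M)^{k/n}$?
\end{ques}
For hypersurfaces in nonnegative Ricci curvature the answer is yes \cite{GL,Sab}. Without curvature assumptions, the volume does not bound the min-max width \cite[Proposition 7.1]{Sab}. This does not answer Question \ref{q}, because a manifold of large width can contain small minimal subvarieties.

We answer Question \ref{q} in the whole range above the middle dimension, for $n\ge6$.
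\begin{thm}\label{thma}
Let $n\ge 6$ and $n/2<k<n$. There are closed Riemannian $n$-manifolds of unit volume for which the least mass of a non-zero stationary integral $k$-varifold is arbitrarily large.
\end{thm}
In particular, these manifolds contain no small closed immersed minimal $k$-submanifold, whatever its topology or Morse index.

The inequality fails by a power of the volume. To state this, we fix the class of varifolds used throughout.
\begin{defn}
A varifold $V$ is admissible if it is non-zero, stationary, and has density at least $1$ almost everywhere with respect to its weight measure. We write $m_k(M)$ for the infimum of the masses $\ms(V)$ of admissible $k$-varifolds in $M$.
\end{defn}
Non-zero stationary integral varifolds are admissible. Our main result concerns the critical dimension $n=2k-1$.
\begin{thm}\label{thmc}
Let $k\ge3$ and $\e>0$. There are closed $(2k-1)$-manifolds $M$ of arbitrarily large volume, each the Riemannian product of a hyperbolic manifold and a circle, such that
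\begin{align*}
m_k(M)\ge\vol(M)^{\frac{2k-3}{3k-4}-\e}.
\end{align*}
\end{thm}
As $k\to\infty$ this exponent tends to $2/3$, while the exponent in Question \ref{q} tends to $1/2$. The hyperbolic factors satisfy the following bounds, which also give the remaining cases of Theorem \ref{thma}.
\begin{thm}\label{thmh}
Let $p\ge3$ and $\e>0$. There are closed hyperbolic $p$-manifolds $K$ of arbitrarily large volume such that
\begin{enumerate}
\item $m_j(K)\ge\vol(K)^{\frac{j-1}{p-1}-\e}$ for all $2\le j<p$,
\item $m_j(K)\ge\vol(K)^{1-\e}$ for all $\frac{p+1}{2}<j<p$.
\end{enumerate}
\end{thm}
The exponent in (1) is the one that the monotonicity formula would give if an embedded ball occupied a fixed fraction of $K$. For comparison, the injectivity radius of principal congruence covers \cite{Mur} gives the exponent $\frac{4(j-1)}{p(p+1)}$.

Theorem \ref{thmh} also answers Question \ref{q} negatively for $(k,n)=(3,4)$ and $(4,5)$. Our argument does not cover the range $k\le n/2$, nor the pairs $(2,3)$ and $(3,5)$.

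\subsection{Earlier work}
The closest earlier work we know is that of Fr\k{a}czyk and Lowe \cite{FL}. They proved that minimal submanifolds of codimension two in closed octonionic hyperbolic manifolds have volume at least linear in the ambient volume. This gives a negative answer for $(k,n)=(14,16)$. Their idea is to play the monotonicity formula against a spectral gap, and Lemma \ref{lemspec} below is a version of that argument.

Detecting cohomology by totally geodesic hypersurfaces goes back to Millson \cite{Mil}. Our covers are analogues of random signings and abelian lifts of graphs \cite{BL,MOP,JMOPT}, and the trace method of Section \ref{seccover} follows the scheme used there. Flat unitary bundles with almost optimal spectral gap were constructed by Magee and Thomas \cite{MT}. Walls in mod $2$ homology covers of graphs were used in \cite{AGS}. Our bound for the fibers of a random linear map is the list decoding argument of Zyablov and Pinsker \cite{ZP}.

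\subsection{Sketch of proof for Theorem \ref{thmc} and Theorem \ref{thmh}}
We start with a congruence hyperbolic $p$-manifold and a family of closed totally geodesic hypersurfaces in it. Assigning a random element of $\F^r$ to each hypersurface defines a cover $K$ of degree $N=2^r$. We take $N$ so large that $\vol(K)=N^{1+o(1)}$.

Away from functions pulled back from the base, integration over balls of radius $R$ in $K$ has operator norm about $e^{(p-1)R/2}$. A stationary $k$-varifold grows at least like $e^{(k-1)R}$. If $k-1>(p-1)/2$, the varifold must therefore be spread over the sheets of the cover, and its mass is at least $cN$. For $p=2k-1$ the two rates agree and this argument gives nothing.

In that dimension we take $p=2k-2$ and multiply $K$ by a circle of length $\Lambda$. There are two possibilities for a stationary $k$-varifold in the product.
\begin{enumerate}
\item It misses some slice $K\times\{y\}$. Then it is tangent to the slices, and its mass is at least $cN$.
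\item It meets every slice. Then we show that its mass is at least about $\Lambda N^{\frac{k-2}{2k-3}}$.
\end{enumerate}
The second case is the heart of the paper. Near each slice we use barriers to grow a tree of broken geodesics with vertices in the support. Each edge crosses a hypersurface that later edges avoid. The hypersurfaces crossed an odd number of times then nearly determine the branch, so the branches end in many different sheets of the cover. Choosing $\Lambda$ to balance the two cases gives Theorem \ref{thmc}.

\subsection{Overview of the paper}
Section \ref{secpre} collects facts about varifolds and hyperbolic space. Section \ref{secwall} constructs the base manifold and its walls. Section \ref{seccover} chooses the cover. Section \ref{secmass} proves the two mass bounds. Section \ref{secpf} deduces the three theorems.

\section{Basic definitions and preliminaries}\label{secpre}
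Fix $p\ge3$ and $0<\e<\frac1{10}$, and set
\begin{align*}
H=p-1.
\end{align*}
The letters $c,C$ denote positive constants that depend only on $p$ and $\e$. We write $|B_t|$ for the volume of a ball of radius $t$ in $\Hy^p$.

\subsection{Varifolds}
Our reference is \cite{Sim}. For a varifold $V$, we write $\mu$ for its weight measure and $S$ for the support of $\mu$. A stationary varifold lifts to a stationary varifold in the universal cover. The local monotonicity formula gives the following.
\begin{fact}\label{fctden}
There is $c_0>0$ with the following property. If $V$ is admissible in a quotient of $\Hy^p$ or $\Hy^p\times\R$ of injectivity radius at least $1$, then
\begin{align}\label{eqden}
\mu(B_{1/2}(z))\ge c_0\quad\textnormal{for all }z\in S.
\end{align}
\end{fact}
We also use a standard maximum principle, compare \cite{Whi}.
\begin{lem}\label{lemmax}
Let $V$ be a stationary $k$-varifold in a complete manifold, $\Omega$ a bounded open set, and $\phi$ a smooth function. Assume that
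\begin{itemize}
\item $\phi\le0$ on $S\cap\partial\Omega$,
\item $\tr_P\nabla^2\phi>0$ for every $k$-plane $P$ at every point of $\Omega\cap\{\phi>0\}$.
\end{itemize}
Then $\phi\le0$ on $S\cap\Omega$.
\end{lem}
\begin{proof}
Let $\delta>0$, and let $\eta$ be smooth and nondecreasing, zero on $(-\infty,\delta]$ and positive elsewhere. The set $S\cap\overline\Omega\cap\{\phi\ge\delta\}$ is a compact subset of $\Omega$. Multiply $\eta(\phi)\nabla\phi$ by a cutoff that is supported in $\Omega$ and equals $1$ near this set. Stationarity gives
\begin{align*}
\int_\Omega\Big(\eta'(\phi)|\nabla^P\phi|^2+\eta(\phi)\tr_P\nabla^2\phi\Big)\,dV=0.
\end{align*}
Hence $S\cap\Omega\cap\{\phi>\delta\}$ is empty.
\end{proof}

\subsection{Hyperbolic geometry}
\begin{fact}\label{fcthyp}
The following hold in $\Hy^p$.
\begin{enumerate}
\item The function $\varrho=\log\cosh d(x,\cdot)$ satisfies $|\nabla\varrho|\le1$ and $\nabla^2\varrho=g-d\varrho^2$.
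\item Let $s$ be the hyperbolic sine of the signed distance to a hyperplane $W$. Then $\nabla^2s=sg$ and $|\nabla s|^2=1+s^2$. Suppose that $s(x)=\sinh d>0$, and that the unit vector $\xi$ at $x$ makes an angle $\beta$ with the direction towards $W$. Then
\begin{align}\label{eqs}
s(\exp_x(\ell\xi))=\sinh d\cosh\ell-\cosh d\sinh\ell\cos\beta.
\end{align}
\item Suppose that a geodesic from $x$ crosses $W$ at $w$ at an angle of at least $\pi/4$. Then $w$ is within distance $1$ of the point of $W$ nearest to $x$, and $\sinh d(x,W)\ge\frac1{\sqrt2}\sinh d(x,w)$.
\end{enumerate}
\end{fact}
The first two statements are immediate in the hyperboloid model. The third follows from the right triangle formulas $\tanh(\text{adjacent})=\cos\alpha\tanh(\text{hypotenuse})$ and $\sinh(\text{opposite})=\sin\alpha\sinh(\text{hypotenuse})$. We call a crossing as in (3) \emph{steep}.

The next lemma is a weak form of Anderson's monotonicity formula \cite{And}.
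\begin{lem}\label{lemmon}
For a stationary $k$-varifold in $\Hy^p$, the function $e^{-(k-1)t}\mu(B_t(x))$ is nondecreasing in $t$.
\end{lem}
\begin{proof}
The field $\nabla\varrho$ has length at most $1$ and divergence at least $k-1$ along every $k$-plane. Testing with radial cutoffs of this field gives $(k-1)\mu(B_t(x))\le\frac{d}{dt}\mu(B_t(x))$ in the sense of distributions.
\end{proof}

\subsection{The averaging operator}
For $R>2$ define
\begin{align*}
Tu(x)=\int_{B_R(x)}u,
\end{align*}
and let $\ka$ be the norm of $T$ on $L^2(\Hy^p)$. The standard estimate for the Harish-Chandra function gives $\ka\le C(p)Re^{HR/2}$. We can therefore fix $R=R(p)$ so that
\begin{align}\label{eqR}
|B_1|\,e^{(H+1)(R-2)/2}\ge4\ka,\qquad |B_R|>3\ka.
\end{align}
Let $T^i(x,x')$ be the kernel of $T^i$. It is nonnegative and radial, and it vanishes when $d(x,x')>iR$.
\begin{fact}\label{fctker}
For $i\ge2$ we have $T^i(x,x')\le C\ka^ie^{-Hd(x,x')/2}$.
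\end{fact}
\begin{proof}
The radial function $u=T^{i-1}(x,\cdot)$ has $L^2$ norm at most $\ka^{i-2}|B_R|^{1/2}$. The sphere about $x$ through $x'$ contains the centers of at least $ce^{Hd(x,x')}$ disjoint balls of radius $R$, and $u$ has the same $L^2$ norm on each of them. Now apply the Cauchy--Schwarz inequality to $T^i(x,x')=\int_{B_R(x')}u$.
\end{proof}

\subsection{The directions in which a varifold continues}
The next lemma concerns only the support, so it is insensitive to multiplicities.
\begin{lem}\label{lemdir}
Let $2\le j<p$, $a=j-1-\e$ and $\ell\ge6$. Let $V$ be a stationary $(j+1)$-varifold in $\Hy^p\times\R$, and let $(x,y_0)\in S$. Let $E$ be the set of unit vectors $\xi\in T_x\Hy^p$ such that
\begin{align*}
(\exp_x(\ell\xi),y)\in S\quad\textnormal{for some }y\in[y_0-\ell,y_0+\ell].
\end{align*}
If $E$ is covered by finitely many spherical caps of radii $r_i\in[e^{-\ell},1]$, then $\sum_ir_i^a\ge c$.
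\end{lem}
\begin{proof}
Let $P$ be a $(j+1)$-plane, and let $e_\alpha$ be the $\Hy^p$-components of an orthonormal basis of $P$. Then
\begin{align}\label{eqplane}
\sum_\alpha|e_\alpha|^2\ge j,\qquad\sum_\alpha\langle e_\alpha,\nu\rangle^2\le|\nu|^2\quad\text{for all }\nu\text{ tangent to }\Hy^p.
\end{align}
Set $\Omega=B_\ell(x)\times(y_0-\ell,y_0+\ell)$ and
\begin{align*}
u_0=\ell^{-2}\big((y-y_0)^2+3(\ell-\varrho)\big).
\end{align*}
On $\overline\Omega$ we have $u_0\ge0$, and $u_0\ge1$ where $|y-y_0|=\ell$. Also $u_0(x,y_0)\le\frac12$. By (\ref{eqplane}) and Fact \ref{fcthyp},
\begin{align*}
\tr_P\nabla^2u_0\le\ell^{-2}\big(2-3(j-1)\big)<0.
\end{align*}

Choose $s_*\ge1$ with $(a+1)(1+s_*^{-2})\le j$. Let $\psi$ be a smooth positive function on $\R$ with $\psi(s)=(s_*/s)^a$ for $s\ge s_*$ and $\psi(s)\ge1$ for $s\le s_*$. For the $i$-th cap, take the hyperplane perpendicular to the ray through its center, at the distance $d$ from $x$ given by $\tanh d=\cos r_i$. Let $s_i$ be the associated function from Fact \ref{fcthyp}, so that $s_i(x)=\cot r_i$, and set $u_i=\psi(s_i)$.

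For $\xi$ in the $i$-th cap, (\ref{eqs}) gives $s_i(\exp_x(\ell\xi))\le e^{-\ell}\cot r_i\le1$, so $u_i\ge1$ at that point. Wherever $u_i<1$ we have $s_i>s_*$, and then
\begin{align*}
\tr_P\nabla^2u_i\le au_i\big((a+1)(1+s_i^{-2})-j\big)\le0.
\end{align*}
Thus Lemma \ref{lemmax} applies to $\phi=1-u_0-\sum_{i\ge1}u_i$. At $(x,y_0)$ it gives
\begin{align*}
\frac12\le\sum_i(s_*\tan r_i)^a\le(2s_*)^a\sum_ir_i^a,
\end{align*}
as required.
\end{proof}

\section{Walls in congruence hyperbolic manifolds}\label{secwall}
\subsection{The lattice and its walls}
Consider the quadratic form
\begin{align*}
f=-\sqrt2\,X_0^2+X_1^2+\cdots+X_p^2,
\end{align*}
and write $f(\cdot,\cdot)$ for its bilinear form. Identify $\Hy^p$ with a sheet of $\{f=-1\}$ and fix a base point $o$. Let $\Ga_0$ be the group of matrices over $\Z[\sqrt2]$ that preserve $f$ and this sheet. It is a cocompact lattice \cite{BHC}. Write $u\mapsto\bar u$ for the Galois conjugation $\sqrt2\mapsto-\sqrt2$. Since $\bar f$ is positive definite, the matrices $\bar\ga$ with $\ga\in\Ga_0$ are uniformly bounded.

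A vector $v\in\Z[\sqrt2]^{p+1}$ with $f(v)>0$ defines a hyperplane $v^\perp$, and these hyperplanes are dense among all hyperplanes. So every geodesic segment of length $1$ crosses one of them at an interior point, at an angle greater than $\pi/4$. This is an open condition on the segment. By cocompactness, finitely many $\Ga_0$-orbits of vectors suffice for all segments. We fix such orbits.
\begin{defn}
A wall is a vector $v$ in one of these orbits. Distances to $v$ and intersections with $v$ refer to the hyperplane $v^\perp$. We say that $v$ separates $x$ from $x'$ if exactly one of $f(v,x)$, $f(v,x')$ is positive.
\end{defn}
Every wall satisfies
\begin{align}\label{eqsize}
|\bar v|\le C,\qquad|v|\le Ce^{d(o,v^\perp)}.
\end{align}
The map $u\mapsto(u,\bar u)$ embeds $\Z[\sqrt2]$ as a lattice in $\R^2$. Together with cocompactness, this gives the first part of the following fact. The second part holds by construction.
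\begin{fact}\label{fctwall}
Every unit ball meets at most $C$ walls. Every geodesic segment of length $1$ crosses a wall steeply at an interior point.
\end{fact}

\subsection{The base manifold}
Let $q$ be a large integer, let $\Ga$ be the kernel of the reduction of $\Ga_0$ modulo $q$, and set
\begin{align*}
\lam=\log q.
\end{align*}
We call the $\Ga$-orbit $[v]$ of a wall $v$ its \emph{class}. The set $\mathcal C$ of classes is finite.
\begin{lem}\label{lemgirth}
For large $q$ the following hold.
\begin{enumerate}
\item We have $d(x,\ga x)\ge\lam$ for all $x\in\Hy^p$ and $\ga\in\Ga\setminus\{1\}$.
\item A closed ball of radius $\lam$ meets at most one wall of each class.
\item The closed manifold $\Ga\backslash\Hy^p$ has volume $b\le e^{C\lam}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $u\in\Z[\sqrt2]^{p+1}$ be non-zero and divisible by $q$. Taking the field norm of a non-zero coordinate gives $|u||\bar u|\ge q^2$.

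Apply this to a non-zero column of $\ga-1$. Since the entries of $\ga$ are at most $Ce^{d(o,\ga o)}$, we get $d(o,\ga o)\ge2\lam-C$. Next apply it to the difference of two distinct walls of the same class. By (\ref{eqsize}), one of them is at distance at least $2\lam-C$ from $o$. Now (1) and (2) follow, because $\Ga$ is normal in the cocompact group $\Ga_0$. Finally, the index of $\Ga$ is at most $q^{2(p+1)^2}$.
\end{proof}

\subsection{The parity cocycle}
\begin{defn}
For $x,x'\in\Hy^p$, let $\Phi(x,x')\in\F^{\mathcal C}$ be the vector whose coordinate at a class is the number, modulo $2$, of walls of that class that separate $x$ from $x'$. We write $\supp\Phi(x,x')$ for the set of classes at which this coordinate is $1$.
\end{defn}
We have
\begin{align*}
\Phi(x,x'')=\Phi(x,x')+\Phi(x',x''),\qquad\Phi(\ga x,\ga x')=\Phi(x,x')\quad(\ga\in\Ga).
\end{align*}
Hence $\Phi(\ga)=\Phi(x,\ga x)$ is independent of $x$ and defines a homomorphism $\Ga\to\F^{\mathcal C}$. Fact \ref{fctwall} implies the following.
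\begin{fact}\label{fctphi}
The set $\supp\Phi(x,x')$ has at most $C(1+d(x,x'))$ elements. When $x$ and $x'$ each range over a unit ball, $\Phi(x,x')$ takes at most $C$ values.
\end{fact}

\section{Choosing an abelian cover}\label{seccover}
\begin{assump}\label{assump}
From now on $q$ is sufficiently large, $o(1)$ refers to $q\to\infty$, and
\begin{itemize}
\item $\rho=\lam^{1/4}$ and $\ell=\lam^{1/2}$,
\item $r=\lfloor\lam^{5/4}\rfloor$, $G=\F^r$ and $N=2^r$,
\item $t_0=(1-\e)H^{-1}\log N$.
\end{itemize}
\end{assump}
Thus $\log\lam\ll\rho\ll\ell\ll\lam\ll t_0\ll\lam^2$, and $b=N^{o(1)}$.

\subsection{Counting loops of even parity}
\begin{lem}\label{lemcount}
For $x\in\Hy^p$ and $0\le t\le\lam^2$,
\begin{align*}
\#\{\ga\in\Ga:\Phi(\ga)=0,\ d(x,\ga x)\le t\}\le\exp\Big(\frac{Ht}2+\frac{C\log\lam}{\ell}\,t+C\ell\Big).
\end{align*}
\end{lem}
\begin{proof}
Let $\ga$ be such an element, and put $m=\lfloor d(x,\ga x)/\ell\rfloor$. For $1\le i\le m$ choose a wall $v_i$ that $[x,\ga x]$ crosses steeply at a point $w_i$ with $i\ell-1<d(x,w_i)<i\ell$. Set $w_0=x$ and $w_{m+1}=\ga x$. Consecutive points $w_i$ are at distance at most $\ell+1$.

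Since $\Phi(\ga)=0$, a second wall of the class $[v_i]$ meets $[x,\ga x]$, say at $w_i'$. Lemma \ref{lemgirth} gives $d(w_i,w_i')>\lam$. Call $i$ \emph{predictable} if $w_i'$ comes before $w_i$. In that case $w_i'$ also comes before $w_{i-1}$.

If fewer than $m/2$ indices are predictable, reverse the segment, translate it by $\ga^{-1}$, and relabel the points. This replaces $\ga$ by $\ga^{-1}$ and exchanges predictable and unpredictable indices. At the cost of a factor $2$, it therefore suffices to count the segments that carry such points $w_i$, with gaps at most $\ell+1$ and at least $m/2$ predictable indices.

Fix a maximal $1$-separated subset of $\Hy^p$. For $1\le i\le m+1$ let $x_i$ be a point of this set within distance $1$ of $w_i$, and let $x_0=x$. The point $x_{m+1}$ determines $\ga$. Fix $m$ and the set of predictable indices, for which there are at most $2^m$ choices. We count the possibilities for $x_i$ once $x_{i-1}$ is known.

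There are always at most $Ce^{H\ell}$ possibilities. Suppose that $i$ is predictable. Then $w_i'$ is within distance $1$ of $[x,x_{i-1}]$, so Fact \ref{fctwall} leaves at most $C\lam^2$ possibilities for $[v_i]$. The class determines $v_i$, because $v_i$ meets the closed ball of radius $\ell+2$ about $x_{i-1}$. By Fact \ref{fcthyp}, the point $x_i$ is within distance $2$ of the point of $v_i$ nearest to $x$. So there are at most $C\lam^2$ possibilities for $x_i$.

The total is at most
\begin{align*}
2\sum_{0\le m\le t/\ell}2^m(C\lam^2)^{m+1}e^{H\ell(m/2+1)},
\end{align*}
which gives the stated bound.
\end{proof}

\subsection{A random linear map}
Let $L:\F^{\mathcal C}\to G$ be linear. For a character $\chi:G\to\{\pm1\}$, let $T_\chi$ be the operator $T$ acting on the functions on $\Hy^p$ that satisfy
\begin{align*}
u(\ga x)=\chi(L\Phi(\ga))\,u(x)\qquad(\ga\in\Ga),
\end{align*}
with the $L^2$ norm over a fundamental domain of $\Ga$. It is self-adjoint and Hilbert--Schmidt. Also set
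\begin{align*}
\mathcal P=\{\Phi(x,x'):d(x,x')\le t_0\}.
\end{align*}
\begin{lem}\label{lemL}
There is a linear map $L$ such that
\begin{enumerate}
\item $\|T_\chi\|\le3\ka$ for every non-trivial character $\chi$,
\item every fiber of $L$ contains at most $C$ elements of $\mathcal P$,
\item $L\circ\Phi:\Ga\to G$ is onto.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $L$ uniformly at random. We show that (1) and (2) each hold with probability $1-o(1)$.

Let $i=2\lceil\lam^{3/2}\rceil$, so that $iR+1\le\lam^2$. For $\chi\ne1$, the character $\chi\circ L$ of $\F^{\mathcal C}$ is uniformly distributed. Therefore
\begin{align*}
\mathbb E\tr T_\chi^i=\int_{\Ga\backslash\Hy^p}\ \sum_{\Phi(\ga)=0}T^i(x,\ga x)\,dx.
\end{align*}
Group the terms by the integer part of $d(x,\ga x)$. Fact \ref{fctker} and Lemma \ref{lemcount} bound the sum by
\begin{align*}
C\ka^i(iR+1)\exp\Big(\frac{C\log\lam}{\ell}(iR+1)+C\ell\Big)\le(2\ka)^i.
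\end{align*}
Since $i$ is even, $\|T_\chi\|^i\le\tr T_\chi^i$. By Markov's inequality, (1) fails with probability at most $Nb(2/3)^i=o(1)$.

By $\Ga$-invariance and Fact \ref{fctphi}, we have $\#\mathcal P\le Cbe^{Ht_0}\le N^{1-\e/2}$. Fix an integer $h$ with $(1-\e/2)(h+1)<h$. Any $h+1$ affinely independent vectors have the same image under $L$ with probability $N^{-h}$. So the probability that this happens for some $h+1$ affinely independent elements of $\mathcal P$ is at most $(\#\mathcal P)^{h+1}N^{-h}=o(1)$. Outside this event, the part of $\mathcal P$ in each fiber lies in an affine subspace of dimension less than $h$. This proves (2) with the constant $2^h$.

Finally, (1) implies (3). Otherwise some $\chi\ne1$ would be trivial on the image of $L\circ\Phi$. Constant functions would then give $\|T_\chi\|\ge|B_R|>3\ka$.
\end{proof}
\begin{defn}
Fix $L$ as in Lemma \ref{lemL}, and set $K=\ker(L\circ\Phi)\backslash\Hy^p$.
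\end{defn}
The manifold $K$ is a regular cover of $\Ga\backslash\Hy^p$ with deck group $G$, and
\begin{align}\label{eqvol}
\vol(K)=bN=N^{1+o(1)}.
\end{align}

\section{Lower bounds for the mass}\label{secmass}
\subsection{Varifolds above the critical dimension}
\begin{lem}\label{lemspec}
Let $k>\frac{p+1}2$. If $V$ is a non-zero stationary $k$-varifold in $K$ satisfying \textnormal{(\ref{eqden})}, then $\ms(V)\ge cN$.
\end{lem}
\begin{proof}
Set $u(x)=\mu(B_1(x))$. Since $k-1\ge(H+1)/2$, Lemma \ref{lemmon} and (\ref{eqR}) give
\begin{align*}
Tu(x)\ge|B_1|\,\mu(B_{R-1}(x))\ge|B_1|\,e^{(k-1)(R-2)}u(x)\ge4\ka\,u(x).
\end{align*}
Let $u_G$ be the average of $u$ over the deck group. Decompose $L^2(K)$ according to the characters of $G$. Then Lemma \ref{lemL} gives
\begin{align*}
4\ka\|u\|^2\le\langle Tu,u\rangle\le|B_R|\,\|u_G\|^2+3\ka\|u\|^2,
\end{align*}
so $\|u\|^2\le C\|u_G\|^2$.

The deck translates of a unit ball are disjoint, so $u_G\le\ms(V)/N$. Since $\int u_G=|B_1|\ms(V)$, we get $\|u_G\|^2\le C\ms(V)^2/N$. On the other hand, (\ref{eqden}) gives $u\ge c_0$ on $B_{1/2}(z)$ for every $z\in S$. Hence
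\begin{align*}
\|u\|^2=\int\Big(\int_{B_1(z)}u\Big)d\mu(z)\ge c_0|B_{1/2}|\,\ms(V).
\end{align*}
These three estimates give $\ms(V)\le C\ms(V)^2/N$.
\end{proof}

\subsection{Varifolds that meet every slice}
\begin{lem}\label{lemtree}
Let $2\le j<p$ and $\Lambda\ge\lam^2$. Let $V$ be an admissible $(j+1)$-varifold in $K\times(\R/\Lambda\Z)$ whose support meets every slice $K\times\{y\}$. Then
\begin{align*}
\ms(V)\ge\Lambda N^{\frac{j-1}{p-1}-2\e}.
\end{align*}
\end{lem}
The rest of this section proves Lemma \ref{lemtree}. There are three steps.
\begin{enumerate}
\item We grow a tree of chains in the lifted support.
\item We show that its branches give many values of $\Phi$.
\item We pass from values of $\Phi$ to separated points of $K$.
\end{enumerate}
Let $\tilde S\subset\Hy^p\times\R$ be the preimage of $S$. Fix any $(x_0,y_0)\in\tilde S$, and put $a=j-1-\e$.

\subsection{Growing chains}
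\begin{defn}\label{defchain}
A chain of length $m\ge0$ consists of points $(x_1,y_1),\dots,(x_m,y_m)$ of $\tilde S$ and walls $v_1,\dots,v_m$ such that, for $1\le i\le m$,
\begin{enumerate}
\item $d(x_{i-1},x_i)=\ell$ and $|y_i-y_{i-1}|\le\ell$,
\item $[x_{i-1},x_i]$ crosses $v_i$ steeply, at a point whose distance to $x_i$ lies in $[2\rho,2\rho+1]$,
\item $[v_i]\in\supp\Phi(x_0,x_m)$,
\item every wall of the class $[v_i]$ is at distance at least $\rho$ from $x_m$.
\end{enumerate}
\end{defn}
\begin{lem}\label{lemext}
A chain of length $m\le t_0/\ell$ has at least $ce^{a\ell}$ extensions to a chain of length $m+1$ whose points $x_{m+1}$ are pairwise at distance at least $\frac14$.
\end{lem}
\begin{proof}
Call a wall \emph{protected} if its class lies in $\supp\Phi(x_0,x_m)$ and its distance from $x_m$ is at least $\rho$. By (3) and (4), all walls in the classes $[v_1],\dots,[v_m]$ are protected. By Fact \ref{fctphi} and Lemma \ref{lemgirth}, at most $C\lam^2$ protected walls meet $B_{2\ell}(x_m)$. For each of these, remove from the unit sphere at $x_m$ the cap of radius $3e^{-\rho}$ centered at the direction towards the wall.

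Let $\xi$ be a remaining direction and put $x'=\exp_{x_m}(\ell\xi)$. We claim that
\begin{equation}\label{eqprot}
\begin{gathered}
\text{no protected wall separates }x_m\text{ from }x',\\
\text{and every protected wall is at distance at least }\rho\text{ from }x'.
\end{gathered}
\end{equation}
This is clear for walls that miss $B_{2\ell}(x_m)$. For the others we use (\ref{eqs}) with $d\ge\rho$ and $\beta\ge3e^{-\rho}$. Then $\tanh d\ge1-2e^{-2\rho}$ and $\cos\beta\le1-4e^{-2\rho}$, so
\begin{align*}
s(x')\ge\sinh\ell\cosh d\,(\tanh d-\cos\beta)\ge e^{-\rho}\sinh\ell\ge\sinh\rho.
\end{align*}
This proves (\ref{eqprot}).

Let $E$ be the set of Lemma \ref{lemdir} at $(x_m,y_m)$, and suppose that the remaining direction $\xi$ belongs to $E$. Set $x_{m+1}=x'$. Choose $y_{m+1}$ from the definition of $E$, and choose $v_{m+1}$ by Fact \ref{fctwall}, so that (1) and (2) hold. By (\ref{eqprot}), conditions (3) and (4) persist for $i\le m$.

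By Fact \ref{fcthyp}, the wall $v_{m+1}$ is at distance at least $\rho$ from both $x_m$ and $x'$. It separates these points, so it is not protected. Hence $[v_{m+1}]\notin\supp\Phi(x_0,x_m)$. By Lemma \ref{lemgirth}, all other walls of its class are at distance at least $\lam-\ell$ from $[x_m,x']$. This gives (3) and (4) for $i=m+1$.

Finally, take a maximal $e^{-\ell}$-separated set of remaining directions in $E$, and let $Z$ be its cardinality. The removed caps and $Z$ caps of radius $e^{-\ell}$ cover $E$. So Lemma \ref{lemdir} gives
\begin{align*}
C\lam^2e^{-a\rho}+Ze^{-a\ell}\ge c.
\end{align*}
The first term is $o(1)$, whence $Z\ge ce^{a\ell}$. Two directions at an angle $\beta\ge e^{-\ell}$ give endpoints whose distance $d$ satisfies $\sinh(d/2)=\sinh\ell\sin(\beta/2)$. Thus $d\ge\frac14$.
\end{proof}

\subsection{Recovering a chain from its parity vector}
\begin{lem}\label{lemvalues}
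As $(x,y)$ ranges over the points of $\tilde S$ with $d(x_0,x)\le t_0$ and $|y-y_0|\le t_0$, the vector $\Phi(x_0,x)$ takes at least $e^{(a-o(1))t_0}$ values.
\end{lem}
\begin{proof}
Put $m=\lfloor t_0/\ell\rfloor$. Starting from the chain of length $0$, Lemma \ref{lemext} produces a rooted tree of chains of depth $m$. It has at least $(ce^{a\ell})^m$ leaves, and their endpoints lie in the stated range.

Fix a value $F$ of $\Phi(x_0,x_m)$. We count the leaves with this value by following the branch from the root. Suppose that its first $i-1$ steps are known. By Definition \ref{defchain}, the class $[v_i]$ lies in $\supp F$, which has at most $C\lam^2$ elements. The class determines $v_i$, since $v_i$ meets $B_\ell(x_{i-1})$. By Fact \ref{fcthyp}, the point $x_i$ is within distance $2\rho+2$ of the point of $v_i$ nearest to $x_{i-1}$. The possible points $x_i$ are $\frac14$-separated, so there are at most $C\lam^2e^{2H\rho}$ choices for the $i$-th step.

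The number of values is therefore at least
\begin{align*}
\Big(\frac{ce^{a\ell}}{C\lam^2e^{2H\rho}}\Big)^m=e^{(a-o(1))t_0},
\end{align*}
by Assumption \ref{assump}.
\end{proof}

\subsection{Proof of Lemma \ref{lemtree}}
The vectors in Lemma \ref{lemvalues} belong to $\mathcal P$. By Lemma \ref{lemL}, their images under $L$ still take at least $e^{(a-o(1))t_0}$ values.

The function $x\mapsto L\Phi(x_0,x)$ is invariant under $\ker(L\circ\Phi)$, so it descends to $K$. By Fact \ref{fctphi}, it takes at most $C$ values on each unit ball of $K$. Hence $S\cap\big(K\times[y_0-t_0,y_0+t_0]\big)$ contains at least $e^{(a-o(1))t_0}$ points at mutual distance at least $1$. Fact \ref{fctden} gives
\begin{align*}
\mu\big(K\times(y_0-t_0-1,y_0+t_0+1)\big)\ge e^{(a-o(1))t_0}.
\end{align*}
The term $o(1)$ does not depend on $V$ or $(x_0,y_0)$. Since $S$ meets every slice, the bound holds for every $y_0$.

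The circle contains $\lfloor\Lambda/(2t_0+2)\rfloor$ disjoint intervals of this form. Moreover $t_0=N^{o(1)}$, and
\begin{align*}
at_0=\frac{(j-1-\e)(1-\e)}{H}\log N\ge\Big(\frac{j-1}{H}-\frac32\e\Big)\log N.
\end{align*}
Summing over the intervals proves the lemma. \qed

\section{Proof of Theorems \ref{thma}, \ref{thmc} and \ref{thmh}}\label{secpf}
\subsection{Proof of Theorem \ref{thmh}}
Let $V$ be an admissible $j$-varifold in $K$. Its product with a circle of length $\Lambda=\lam^2$ is admissible, meets every slice, and has mass $\Lambda\ms(V)$. So Lemma \ref{lemtree} gives
\begin{align*}
\ms(V)\ge N^{\frac{j-1}{p-1}-2\e}.
\end{align*}
If $j>\frac{p+1}2$, then Fact \ref{fctden} and Lemma \ref{lemspec} give $\ms(V)\ge cN$. Since $\e$ is arbitrary, both statements follow from (\ref{eqvol}) as $q\to\infty$. \qed

\subsection{Proof of Theorem \ref{thmc}}
Take $p=2k-2$, and set
\begin{align*}
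\theta=\frac{k-2}{2k-3},\qquad\Lambda=N^{1-\theta},\qquad M=K\times(\R/\Lambda\Z).
\end{align*}
Let $V$ be an admissible $k$-varifold in $M$. If its support meets every slice, then Lemma \ref{lemtree} with $j=k-1$ gives $\ms(V)\ge N^{1-2\e}$.

Otherwise the circle coordinate lifts to a smooth real function $y$ near the support. Testing stationarity with $y\,\partial_y$ gives
\begin{align*}
\int|\nabla^Py|^2\,dV=0.
\end{align*}
So almost every plane of $V$ is tangent to a slice. The pushforward of $V$ to $K$ is then a stationary $k$-varifold of the same mass. It satisfies (\ref{eqden}), because $V$ does and the projection is $1$-Lipschitz. Since $k>\frac{p+1}2$, Lemma \ref{lemspec} gives $\ms(V)\ge cN$.

Thus for large $q$ we have
\begin{align*}
m_k(M)\ge N^{1-2\e},\qquad\vol(M)=N^{2-\theta+o(1)}.
\end{align*}
As $\frac1{2-\theta}=\frac{2k-3}{3k-4}$ and $\e$ is arbitrary, the theorem follows. \qed

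\subsection{Proof of Theorem \ref{thma}}
The ratio $m_k(M)/\vol(M)^{k/n}$ is invariant under scaling, so it suffices to show that it is unbounded.

If $n\le2k-2$, apply part (2) of Theorem \ref{thmh} with $p=n$ and $\e<1-k/n$.

If $n=2k-1$, then $n\ge6$ forces $k\ge4$, and
\begin{align*}
\frac{2k-3}{3k-4}-\frac{k}{2k-1}=\frac{(k-1)(k-3)}{(3k-4)(2k-1)}>0.
\end{align*}
Apply Theorem \ref{thmc} with $\e$ smaller than this difference. \qed

\end{document}
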